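\documentclass[aps,twocolumn,showpacs]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Proving super diffusion in smooth convex time-dependent billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}


\pacs{05.45.-a, 05.40.Fb, 45.20.Jj}

\begin{abstract}
Super diffusion of the velocity is proved for a family of deterministic billiards with a smooth, strictly convex and periodically moving boundary. The boundary can be taken arbitrarily close, with any number of derivatives, to a static circle or to any static ellipse. For a set of initial conditions of infinite measure, the velocity leaves an initial plateau and grows linearly with the number of collisions, hence exponentially in time. The slope and the crossover are obtained from the collision mapping with no statistical assumption, and the relative error is uniform in the number of collisions. The gain per period is a cross ratio fixed by two resonances. As a consequence, the mean velocity of an ensemble grows with exponent exactly $1$.
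\end{abstract}
\maketitle

Repeated elastic collisions with a moving wall can raise the energy of a particle without bound, an effect known as Fermi acceleration \cite{Fermi}. In a time-dependent billiard it is measured by the growth of the mean velocity $\overline V$ with the number $n$ of collisions, and the outcome depends on the shape of the table \cite{LRA}. In a smoothly breathing circle the energy stays bounded \cite{KP}. For an oscillating oval, Hansen, Ciro, Caldas and Leonel \cite{HCCL} describe a plateau, a stage of normal diffusion and a final stage of super diffusion by the law $\overline V=(V_0^2+2\eta_2n)^{1/2}+\eta_1\chi^*n$. Their derivation assumes that the phase space distribution factorizes, and it takes the shape of the factors from simulations. Linear growth in $n$, which means exponential growth in time, is also predicted by probabilistic models of non-ergodic systems \cite{STR,GRT,Bat,PT}. Much less has been proved. Gelfreich and Turaev \cite{GT} built exponentially accelerating orbits from a horseshoe, with no lower bound on their measure. Dettmann, Fain and Turaev \cite{DFT} found orbits of unbounded energy near a driven ellipse and left open whether they have positive measure. Zhou \cite{Zhou}, and Karagulyan and Zhou \cite{KZ}, obtained large sets of exponentially accelerating orbits in rectangles with moving slits. There the horizontal speed is fixed at an exact resonance, so these sets are still null in the four dimensional phase space. As far as we know, no smooth periodically driven billiard has been proved to accelerate a set of positive measure. This letter gives such a proof, together with the law of growth. A thin beam is carried around a closed cycle by two resonances, and the particles that ever fail to follow it are shown to have finite total measure.

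Capture into resonance in slowly driven billiards was studied by Itin and Neishtadt \cite{IN}, and the transport of beams in resonance islands is a tool of accelerator physics \cite{BCG}. Turaev \cite{Tur} used the periodic creation and destruction of an integral to obtain exponential growth in quantum systems. Our contribution is the cycle described below and the control of its errors for all time.

The billiards we consider are ellipses with a small ripple,
\begin{equation}\label{wall}
\gamma(\theta,t)=\big(\cos\theta,\sqrt{1-s^2}\,\sin\theta\big)+\epsilon\,h(\theta,s)\vec N ,
\end{equation}
where $\vec N$ is the outward unit normal of the ellipse. The eccentricity $s(t)$ and the amplitude $\epsilon(t)\ge0$ are $C^\infty$ and $2\pi$-periodic. The ripple is switched on twice per period, each time with its own profile $h$.

A collision is described by $\theta$, $t$ and the outgoing velocity $\vec V$, which has modulus $V$ and makes an angle $\alpha$ with the tangent. A variable used as a subscript denotes a partial derivative, a prime denotes the next iterate, and $\Delta X=X'-X$. The quantities $p=\vec V\cdot\gamma_\theta$ and $E=V^2/2-\vec V\cdot\gamma_t$ are unchanged by an elastic reflection. The differential of $|\gamma'-\gamma|^2/[2(t'-t)]$ is $(p'd\theta'-E'dt')-(p\,d\theta-E\,dt)$, so the collision mapping is exact symplectic \cite{KMKC}. We set $W=\sqrt{2E}$, $\delta=1/W$, $u=p/W$ and $z=(\theta,u)$. Then $W=V+O(1)$, with $W=V$ when the wall is at rest, and the invariant measure is
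\begin{equation}\label{mu}
d\mu=W^2\,d\theta\,du\,dt\,dW .
\end{equation}
The vector $\vec e=\delta\vec V$ solves $\vec e\cdot\gamma_\theta=u$ and $|\vec e\,|^2-2\delta\,\vec e\cdot\gamma_t=1$. The next collision solves $\gamma(\theta,t)+l\vec e=\gamma(\theta',t+\delta l)$, and $\Delta E=-\vec V\cdot\Delta\gamma_t$. Away from grazing angles, the implicit function theorem makes these solutions smooth in $(z,t,\delta)$ down to $\delta=0$, and gives
\begin{align}
z'&=f(z)+\delta(\dot s\,g_1+\dot\epsilon\,g_2)+O(\delta^2),\nonumber\\
t'&=t+\delta L+O(\delta^2),\label{map}\\
W'&=W-L_t+O(\delta).\nonumber
\end{align}
Here $f$ is the mapping of the table frozen at time $t$, $L(\theta,\theta',t)$ is its chord length, and $g_1,g_2$ are smooth functions of $(z,s,\epsilon)$. The remainders keep their size when differentiated in $z$, $t$ and $\ln W$. In particular, one period contains $O(W)$ collisions and changes $W$ by a bounded factor.

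We write $X\asymp X_1$ when the ratio lies between two positive constants. The result to be proved is the following. \emph{Fix $0<\kappa\le1/8$ and a static ellipse with unit major semi-axis, which may be the circle. Every $C^\infty$ neighborhood of this boundary, in the variables $(\theta,t)$, contains a strictly convex periodic boundary (\ref{wall}) with the following property. There are an open set $\mathcal C$ of initial collisions with $\mu(\mathcal C)=\infty$, constants $\lambda>1$ and $c>0$, and a positive continuous $2\pi$-periodic function $\Sigma$ such that, outside a subset of $\mathcal C$ of finite measure,}
\begin{equation}\label{law}
V_n=\Sigma(t_n)\,(n+n_\times)\,[1+O(V_0^{-c})]
\end{equation}
\emph{uniformly for all $n\ge0$, where $n_\times=V_0/\Sigma(t_0)$. On the same orbits $V_n\asymp V_0\lambda^{(t_n-t_0)/2\pi}$.} The gain $\lambda$ and the slope $\Sigma$ are given in eqs. (\ref{gain}) and (\ref{slope}), and the consequence for the mean velocity in eq. (\ref{mean}).

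To define the motion of the wall we recall some classical facts about the static ellipse \cite{Tab}. Orbits that circulate counterclockwise around the foci lie on invariant curves $u=S_\theta(\theta,A,s)$, labeled by $A=\oint u\,d\theta$, with $S(0,A,s)=0$. The variables $\varphi=S_A$ (mod $1$) and $A$ are canonical and analytic. In them $f$ is the rotation $\varphi'=\varphi+\rho(A,s)$, where $\rho_A<0$ and $\rho$ ranges over $(0,1/2)$. The caustic has length $A$, and the boundary is traced by a string of length $A+Q$ around it, with $Q(A,s)>0$. On each invariant curve $L-S(\theta')+S(\theta)=Q$, and the left side is stationary in $\theta'$. We differentiate this identity and denote the average over $\varphi$ by $\langle\cdot\rangle$. With the periodic function $\Phi=S-A\varphi$, the result is
\begin{equation}\label{ids}
\begin{gathered}
Q_A=-\rho,\qquad Q_s=\langle L_s\rangle,\\
L=\ell+\Delta\Phi,\qquad \ell=\langle L\rangle=Q+\rho A .
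\end{gathered}
\end{equation}
The two actions of the particle and their ratio are
\begin{equation}
I_1=WQ,\qquad I_2=WA,\qquad x=A/Q ,
\end{equation}
and $x_A=\ell/Q^2>0$. As $\rho\to1/2$ the caustic collapses onto the focal segment and $x\to2s/(1-s)$. This limit depends on $s$, so by analyticity $(\partial x/\partial s)_\rho\ne0$ on an open dense set. In that set we choose a base point with $\rho$ irrational and with $s$ close to the prescribed eccentricity. On a small compact neighborhood $\mathcal N$ of it, $(\rho,x)$ can replace $(A,s)$ as coordinates, and $(\partial\rho/\partial s)_x\neq0$.

In the interior of $\mathcal N$ we take a small rectangle with $x_1<x_2$ and rational $\rho_1<\rho_2$, and run through its corners in the order
\begin{equation}\label{cycle}
(\rho_1,x_1),\quad(\rho_1,x_2),\quad(\rho_2,x_2),\quad(\rho_2,x_1).
\end{equation}
The period is divided into eight equal parts, in which four rests at the corners alternate with four legs along the sides. On each leg $s(t)$ passes from one corner value to the next, following a fixed smooth monotone profile that is constant near both ends. The two legs with constant $x$ are called free. On them, and during the rests, $\epsilon=0$. The two legs with constant $\rho$ are called resonant. On such a leg let $q$ be the denominator of $\rho$ in lowest terms, and let $A=A_*(s)$ be the curve with that rotation number. We choose
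\begin{equation}\label{ripple}
h=\frac{\cos2\pi q\varphi}{2qb\sin\alpha},\qquad b=q\rho_A,\qquad \epsilon=r^2(t),
\end{equation}
where $\varphi$, $\alpha$ and $\rho_A$ are evaluated on that curve. The ratio $r/r_0\le1$ is a fixed smooth function, positive inside the leg and equal to $e^{-1/|t-t_*|}$ near each end $t_*$. Taking first the rectangle and then the constant $r_0$ small puts the wall in the prescribed neighborhood and keeps it strictly convex.

The set $\mathcal C$ consists of the collisions during the first rest with
\begin{equation}\label{beam}
V>V_*,\qquad |x-x_1|<V^{-\kappa},
\end{equation}
where the large constant $V_*$ is chosen last. By eq. (\ref{mu}) its measure is infinite. We follow one of these orbits during one period. Let $W_0$ be its initial velocity and $w=W_0^{-\kappa}$, so that $\delta=O(w^8)$. The positive constants $C$ and $c$, and those implied by $O(\cdot)$, may depend on the billiard but not on the orbit. The symbol $\Lambda$ stands for a fixed power of $\ln W_0$. All of these may change from line to line. The estimates are made while the orbit stays in $\mathcal N$, and they show that it does not leave.

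We begin with a free leg. The quantity $\xi=\delta\dot s$ does not change sign and obeys $\Delta\xi=O(\delta^2)$. Equation (\ref{map}) gives $\varphi'=\varphi+\rho+O(\delta)$ and
\begin{equation}\label{incr}
\Delta\ln I_j=\xi\psi_j+O(\delta^2),\qquad \Delta\rho=\xi R+O(\delta^2),
\end{equation}
where $\psi_1,\psi_2,R$ are smooth functions of $(\varphi,A,s)$ that depend only on the family of ellipses.

Both $\psi_j$ have zero mean. To see this, make the canonical change generated by $\tilde WS(\theta,I/\tilde W,s(t))-\tilde Et$, with $\tilde W=(2\tilde E)^{1/2}$. It turns $p\,d\theta-E\,dt$ into $I\,d\tilde\varphi-\tilde E\,d\tilde t$ plus an exact form, where
\begin{equation}
\tilde\varphi=\varphi+O(\delta),\qquad \tilde t=t-\delta\Phi+O(\delta^2),
\end{equation}
and where $\tilde W-W$ and $I-I_2$ are smooth functions of $(z,t,\delta)$. Consider a loop on which $I$, $\tilde E$ and $\tilde t$ are constant. By eq. (\ref{ids}), $\Delta\tilde t=\delta\ell+O(\delta^2)$, so the derivative of $\tilde t'$ along the loop is $O(\delta^2)$. Also $\Delta\tilde E=O(W)$. Since the mapping is exact,
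\begin{equation}
\oint\Delta I\,d\tilde\varphi'=\oint\Delta\tilde E\,d\tilde t'=O(\delta).
\end{equation}
The increment of $I-I_2$ has mean $O(\delta)$, because the rotation preserves $d\varphi$. Letting $\delta\to0$ we obtain $\langle\psi_2\rangle=0$. To first order we therefore have $\langle\Delta\ln W\rangle=-\xi Q_s$, $\langle\Delta A\rangle=\xi AQ_s$ and $\langle\Delta s\rangle=\xi\ell$. It follows that
\begin{equation}
Q\langle\psi_1\rangle=Q_s(-Q-\rho A+\ell)=0 .
\end{equation}
Thus $x$ has no mean drift, and $\langle R\rangle=\ell\,(\partial\rho/\partial s)_x\ne0$.

We next show that no orbit lingers at a resonance, by a variant of Arnold's argument for two frequencies \cite{Arnold}. At the base point $\rho$ is irrational, so any finite set of nonconstant Fourier modes of $R$ can be removed by adding $\Psi(\varphi+\rho)-\Psi(\varphi)$, with $\Psi$ a trigonometric polynomial. We choose $\Psi$ so that $R+\Psi(\varphi+\rho)-\Psi(\varphi)$ has no zero there. Before choosing the rectangle we shrink $\mathcal N$ so that the same holds on all of $\mathcal N$. Up to $O(\delta^2)$, the increments of $\rho+\xi\Psi$ then have a fixed sign and modulus at least $c|\xi|$. Now take any interval of length $\beta$, and add these increments between the first and the last visit of $\rho$ to it. This shows that the sum of $|\xi|$ over all visits is $O(\beta+\delta)$.

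Let $a_m(A,s)e^{2\pi im\varphi}$, $m\ne0$, be a Fourier mode of $\psi_j$, and let $\|a_m\|$ be the $C^1$ norm of its coefficient. Take a smooth cutoff $\chi(\rho)$ that vanishes when $m\rho$ is within $\beta$ of an integer, equals $1$ when it is farther than $2\beta$, and has derivative $O(|m|/\beta)$. The part of the mode weighted by $1-\chi$ lives on $O(|m|)$ intervals of length $4\beta/|m|$. It contributes $O(\beta+|m|\delta)\|a_m\|$ to the change of $\ln I_j$. The part weighted by $\chi$ equals the increment of
\begin{equation}
\xi\,\chi\,a_m\,e^{2\pi im\varphi}/(e^{2\pi im\rho}-1),
\end{equation}
up to $O(|m|\delta^2\beta^{-2})\|a_m\|$ per collision. We add $O(1/\delta)$ collisions, take $\beta=W_0^{-1/3}$ and use $\sum|m|\,\|a_m\|<\infty$. Every orbit then satisfies, throughout a free leg,
\begin{equation}\label{free}
I_j=I_j^{\rm in}\,[1+O(W_0^{-1/3})],\qquad j=1,2,
\end{equation}
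where ``in'' marks the value on entry.

On a resonant leg we group the collisions into steps of $q$, starting in the preceding rest and ending in the following one. Primes and $\Delta$ now refer to steps. Equation (\ref{map}) still holds, with $f$ replaced by $F=f^q$ and $L$ by the sum of $q$ chords. The ripple adds $\epsilon L_1+O(\epsilon^2)$ to the generating function $L$, where $L_1$ is the sum of $h\sin\alpha$ at the two ends of the chord. Each collision in the frozen table therefore changes $A$ by $\epsilon\,\partial_\varphi L_1+O(\epsilon^2)$. On the resonant curve the $q$ values of $L_1$ add up to $b^{-1}\cos2\pi q\varphi$. With $y=b(A-A_*)$ and $U=1-\cos2\pi q\varphi$, the mapping $F$ reads
\begin{equation}\label{pend}
\begin{aligned}
\varphi&\mapsto\varphi+y+O(y^2+\epsilon),\\
y&\mapsto y-\epsilon U_\varphi+O(\epsilon|y|+\epsilon^2).
\end{aligned}
\end{equation}
We need two approximate integrals of $F$, both accurate to a high order $M$.

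The first is valid at all angles. A smooth family of exact symplectic mappings ${\rm id}+O(\tau)$ agrees, to every order in $\tau$, with the time-$\tau$ flow of a formal Hamiltonian, which is unique up to constants \cite{BG}. We apply this after the scaling $y=\tau\hat y$, $\epsilon=\tau^2\hat\epsilon$, and normalize the Hamiltonian to vanish at $\varphi=y=0$. By uniqueness its terms are homogeneous under this scaling, hence polynomial in $(y,\epsilon)$. Truncation gives a smooth function $H$ with
\begin{equation}\label{H}
\begin{gathered}
H=\tfrac12y^2+\epsilon U+O(|y|^3+\epsilon|y|+\epsilon^2),\\
H\circ F-H=O\big((|y|+r)^M\big).
\end{gathered}
\end{equation}

The second is valid near the centers of the islands, for all $r\le r_0$. In the variables $\varphi$ and $Y=y/r$ we have $F={\rm id}+rX$, where $X$ is smooth down to $r=0$ and there equals the pendulum field $(Y,-U_\varphi)$. The $q$ minima of $U$ continue to $q$ fixed points of $F$, which $f$ permutes cyclically. They form an elliptic periodic orbit with perimeter $P(t)=q\ell+O(\epsilon)$ and multipliers $e^{\pm ir\nu}$, where $\nu(r,s)$ is smooth and nonzero. At each fixed point we put $F$ in Birkhoff normal form up to order $M$. If $r_0$ is small for the given $M$, the divisors $e^{ijr\nu}-1$ that occur are $r$ times smooth nonvanishing functions. The terms to be removed also carry a factor $r$, because every conjugate of $F$ is the identity at $r=0$. The normalization is therefore smooth down to $r=0$. It provides a complex coordinate $\zeta$, with area element $d\varphi\,dY$, in which
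\begin{equation}\label{BNF}
\begin{gathered}
F\zeta=e^{ir\nu}\zeta\,[1+O(r|\zeta|^2)],\\
|F\zeta|=|\zeta|\,[1+O(|\zeta|^M)].
\end{gathered}
\end{equation}

Let $0<\sigma\le1/8$ be a constant, fixed below in terms of $q$ alone. We take $M\ge4/(\sigma\kappa)$ and only then choose $r_0$. The two end portions of the leg where $r\le w^{1-\sigma}$ are called ramps, and the part between them is called transport. On the ramps $s$ is constant and $|\dot r|/r=\ln^2(r_0/r)$. There we measure the distance from resonance by the area
\begin{equation}\label{J}
J=\frac2{|b|}\int_0^1\!\sqrt{2(H-\epsilon U)_+}\,d\varphi=\frac{r}{|b|}\,\mathcal J(k),
\end{equation}
where $k=H/\epsilon$ and $\mathcal J(k)$ is the area of $\{Y^2/2+U\le k\}$. During the transport we use $J=\pi qr|\zeta|^2/|b|$ instead. The bound $J=O(w)$ implies $y=O(w^{1-\sigma})$ on the ramps and $\zeta=O(w^{\sigma/2})$ in the transport, so both remainders of order $M$ are then $O(\delta^2)$. Where the stages meet, $\mathcal J(k)=\pi q|\zeta|^2+O(|\zeta|^3+r)$, and the two definitions differ by $O(w^{1+\sigma/2})$. At the ends of the leg $J=2|A-A_*|\,[1+O(w)]$.

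Some particles stay too long at a saddle and must be discarded. Fix a small $d_0>0$. Let $\mathcal B$ be the set of collisions on a resonant leg, with $W$ large and $W^{-2\kappa}\le r\le W^{-\kappa/2}$, after which $(\varphi,Y)$ remains within distance $d_0$ of a saddle of the pendulum for $n_{\mathcal B}=\lceil r^{-1}\ln^2W\rceil$ steps. Suppose that $WJ\le K$ on entry, where $K\asymp W_0w$. We claim that, as long as the orbit avoids $\mathcal B$,
\begin{equation}\label{res}
\begin{gathered}
WP=(WP)^{\rm in}\,[1+O(w^c)],\\
WJ\le K\,[1+O(w^c)].
\end{gathered}
\end{equation}

The first relation holds as long as $J=O(w)$. On a ramp $\Delta\ln W=O(\delta|\dot\epsilon|+\delta^2)$, so $W$ and $P$ change by factors $1+O(w)$. In the transport we use that the perimeter of a periodic orbit is stationary with respect to its vertices. Equation (\ref{map}) then gives
\begin{equation}\label{long}
\begin{gathered}
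\Delta W=-\dot P+O(|\zeta|+\delta),\\
\Delta t=\delta\,[P+O(|\zeta|+\delta)],
\end{gathered}
\end{equation}
so that $\Delta\ln(WP)=O(\delta w^{\sigma/2})$ on each of $O(1/\delta)$ steps.

For the second relation it is enough to show that $\ln(WJ)$ changes by $O(w^c)$ along any piece of orbit, within one stage, on which $J\asymp w$. Indeed, one step changes $H$ and $\epsilon$ by $O(\delta)$, or $\zeta$ and $\ln r$ by $O(\delta/r)$ relative to the frozen mapping. In either case it changes $J$ by $O(w^2)$. If the bound failed, the piece between its first failure and the last earlier step with $WJ\le K$ would give a contradiction. We apply this to the three stages in turn, enlarging $K$ by a factor $1+O(w^c)$ each time.

Consider such a piece on a ramp, where $W$ is constant to the required accuracy. From eq. (\ref{H}), $H_\epsilon=U+O(w^{1-\sigma})$, and the gradient of $H$ in $(\varphi,y)$ is $O(w^{1-\sigma})$. Equation (\ref{map}) yields
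\begin{equation}\label{dH}
\begin{aligned}
\Delta H&=\delta\dot\epsilon P\,[U+O(w^{1-\sigma})]+O(\delta^2),\\
\Delta\epsilon&=\delta\dot\epsilon P\,[1+O(w^{1-\sigma})]+O(\delta^2).
\end{aligned}
\end{equation}
While $r\le w^{1+\sigma}$, the total changes of $H$ and $\epsilon$ are $O(w^{2+2\sigma})$. By eq. (\ref{J}) that of $J$ is $O(w^{1+\sigma})$, as required. In the remaining range $w^{1+\sigma}\le r\le w^{1-\sigma}$, the condition $J\asymp w$ gives $cw^\sigma\le k\le Cw^{-2\sigma}$ and $k=Y^2/2+U+O(w^{1/2})$. Moreover $|\Delta\ln r|\asymp\delta\ln^2W$. From eqs. (\ref{pend}) and (\ref{dH}) we find
\begin{align}
(\Delta\varphi,\Delta Y)&=r\,[(Y,-U_\varphi)+O(w^{1/2})],\label{euler}\\
\Delta k&=-[Y^2+O(w^{1/2})]\,\Delta\ln r .\label{dk}
\end{align}
Each step thus advances the pendulum by a time $r$, while $k$ drifts slowly through the separatrix value $2$. Such crossings are classical \cite{sep}, but we need a bound that holds for every orbit outside $\mathcal B$.

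We cut the piece into blocks. A block that starts with $|k-2|\ge w^\sigma$ lasts one period of the pendulum orbit through its first point, rounded to a whole number of steps. A block that starts with $|k-2|<w^\sigma$ lasts $2n_{\mathcal B}$ steps. Any block has at most $\Lambda/r$ steps and changes $k$ and $\ln r$ by $O(w)$, so a final incomplete block can be ignored. Within a block, $\Delta\ln r$ is constant up to a factor $1+O(w^{1/2})$.

In a block of the first kind the period lies between $cw^\sigma$ and $C+C_q\sigma\ln(1/w)$, where $C_q$ denotes constants that depend only on $q$. By eq. (\ref{euler}) and Gronwall's inequality, the orbit follows the pendulum within $O(w^{1/2-C_q\sigma})$. On a pendulum orbit the mean of $Y^2$ is
\begin{equation}
\frac{\oint Y\,d\varphi}{\oint d\varphi/Y}=\frac{\mathcal J}{\mathcal J_k}\ge cw^\sigma .
\end{equation}
The first two derivatives of $\ln\mathcal J$ are $O(w^{-C_q\sigma})$ in this range. By eq. (\ref{dk}), the block changes $\ln(r\mathcal J)$ by $O(w^{1/2-C_q\sigma})$ times its change of $\ln r$. We now fix $\sigma$ so that all these exponents exceed $1/4$. Since $\ln r$ is monotone and varies by $O(\ln W_0)$, the blocks of the first kind change $\ln J$ by $O(\Lambda w^{1/4})$ in total. Over each of them, $k$ moves in the direction opposite to $r$.

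In a block of the second kind $Y^2/2+U=2+o(1)$. The block does not start in $\mathcal B$, so at some step of its first half the orbit is farther than $d_0$ from the saddles. Then $|Y|\ge c$ during at least $c/r$ steps, and the mean of $Y^2$ over the block is at least $c/\ln^2W$. By eq. (\ref{dk}), $k$ again moves opposite to $r$, and the change of $\ln r$ is at most $\Lambda$ times that of $k$. Thus $k$ is monotone from block to block. The blocks of the second kind are therefore consecutive, and together they change $k$ by $O(w^\sigma)$ and $\ln r$ by $O(\Lambda w^\sigma)$. The function $\mathcal J$ is H\"older continuous with exponent $1/2$, so they change $\ln J$ by $O(w^{\sigma/2})$. This settles both ramps.

Consider next a piece in the transport, on which $r|\zeta|^2\asymp w$ and hence $cw^{1/2}\le|\zeta|\le Cw^{\sigma/2}$. In the moving coordinate $\zeta$, eq. (\ref{map}) becomes
\begin{equation}
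\zeta'=F\zeta+\delta\,G(\zeta,t)+O(\delta^2r^{-2}).
\end{equation}
Here $G$ is a combination of $\dot s/r$ and $\dot r/r$ with coefficients smooth in $(\zeta,r,s)$. Since $r$ is bounded below wherever $\dot s\ne0$, the function $G$ and its derivatives of any fixed order are $O(\Lambda)$. We write $e^{-ir\nu}G=G_0+G_1\zeta+G_2\bar\zeta+O(\Lambda|\zeta|^2)$, with coefficients that depend on $t$. Equation (\ref{BNF}) gives $\zeta'=e^{ir\nu}\zeta\,[1+O(w)]$ and
\begin{equation}\label{dz}
\begin{aligned}
\Delta\ln|\zeta|^2={}&2\delta\,{\rm Re}\big(G_0/\zeta+G_1+G_2\bar\zeta/\zeta\big)\\
&+O(\delta\Lambda|\zeta|).
\end{aligned}
\end{equation}
The terms with $G_0$ and $G_2$ equal the increment of
\begin{equation}
2\delta\,{\rm Re}\left[\frac{G_0}{(e^{-ir\nu}-1)\zeta}+\frac{G_2\bar\zeta}{(e^{-2ir\nu}-1)\zeta}\right],
\end{equation}
up to $O(\delta\Lambda w/(r|\zeta|))=O(\delta\Lambda|\zeta|)$. This function is itself $O(w)$, so those terms do not accumulate.

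The term with $G_1$ is fixed by the invariance of $\mu$. In the variables $(\zeta,t,W)$ its density is $W^2D$, with $D(t)=r/|b|$. We evaluate the Jacobian at $\zeta=0$, for fixed $t$ and $\delta\to0$. There $t'=t+\delta P+O(\delta^2)$ and $W'=W-\dot P+O(\delta)$. The $\zeta$ block has determinant $1+2\delta\,{\rm Re}\,G_1$ and the $(t,W)$ block has determinant $1+\delta\dot P$, both up to $O(\delta^2)$. The cross terms contribute $O(\delta^2)$, because $\partial\zeta'/\partial t$ and $\partial t'/\partial\zeta$ are $O(\delta)$ while $\partial\zeta'/\partial W=O(\delta^2)$. The density changes by the factor $1-2\delta\dot P+\delta P\dot D/D+O(\delta^2)$. The product of the three factors must be $1$ to first order, so
\begin{equation}
2\,{\rm Re}\,G_1=\dot P-P\dot D/D .
\end{equation}
By eq. (\ref{long}) this means that $2\delta\,{\rm Re}\,G_1=-\Delta\ln(WD)+O(\delta\Lambda|\zeta|)$ along the orbit. Adding eq. (\ref{dz}) over $O(1/\delta)$ steps, we find that $\ln(WJ)$ changes by $O(\Lambda w^{\sigma/2})$. This completes the proof of eq. (\ref{res}).

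The four legs can now be joined. On a free leg $I_1$ is conserved, and between the ends of a resonant leg $W\ell=I_1(1+\rho x)$ is conserved. Over the cycle (\ref{cycle}), both $I_1$ and $V$ are therefore multiplied by $\lambda[1+O(w^c)]$, where
\begin{equation}\label{gain}
\lambda=\frac{(1+\rho_1x_1)(1+\rho_2x_2)}{(1+\rho_1x_2)(1+\rho_2x_1)} .
\end{equation}
The numerator exceeds the denominator by $(\rho_2-\rho_1)(x_2-x_1)$, so $\lambda>1$. To follow the width of the beam, consider $I_1^2|x-x_*|$ during the rests, where $x_*$ is the value of $x$ at the current corner. Initially it is at most $I_1^2w\asymp W_0^2w$. A free leg preserves this bound up to a factor $1+O(w)$, by eq. (\ref{free}) and because $W_0^{-1/3}\le w^2$. At the ends of a resonant leg, $x_A=\ell/Q^2$ gives
\begin{equation}
I_1^2|x-x_*|=\tfrac12(W\ell)(WJ)\,[1+O(w)] .
\end{equation}
Hence the entry condition of eq. (\ref{res}) holds, and the bound is preserved up to a factor $1+O(w^c)$. After one period,
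\begin{equation}
|x-x_1|\le\lambda^{-2}w\,[1+O(w^c)] .
\end{equation}
The new value of $V^{-\kappa}$ is $\lambda^{-\kappa}w[1+O(w^c)]$, which is larger when $V_*$ is large. The orbit thus satisfies eq. (\ref{beam}) again, with a velocity at least $\sqrt\lambda$ times greater. The argument repeats for ever unless the orbit meets $\mathcal B$.

It remains to show that few orbits do so. Fix the values of $t$ and $W$ at a point of $\mathcal B$, and note that $\delta\le r^4$. We scale $y$ by the initial value of $r$, which changes only by a factor $1+o(1)$ in $n_{\mathcal B}$ steps. As coordinates we take the unstable and stable components of $(\varphi,Y)$ at the saddle, together with $r^{-5/2}t$ and $r^{-5/2}\ln W$. The derivatives of $(\varphi',Y')$ with respect to $(t,\ln W)$ are $O(1/r)$. The increments of $(t,\ln W)$ and their derivatives are $O(\delta)$. In the new coordinates both couplings are $O(r^{3/2})$, so near the saddle one step has the Jacobian matrix
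\begin{equation}
{\bf 1}+r\,[{\rm diag}(2\pi q,-2\pi q,0,0)+O(d_0)+o(1)] .
\end{equation}
Take two orbits that stay near the saddle, and suppose that the first component of their difference is the largest in modulus. For small $d_0$, the mean value theorem shows that it remains the largest and grows at least by the factor $1+r$ per step. Near each saddle, a line in the unstable direction therefore meets $\mathcal B$ in a set of diameter $O(e^{-c\ln^2W})$. By Fubini's theorem,
\begin{equation}\label{bad}
\mu(\mathcal B\cap\{v\le W\le2v\})=O(e^{-c\ln^2v}).
\end{equation}
Suppose that an orbit from $\mathcal C$ first meets $\mathcal B$ with $v\le W\le2v$. Its velocity has grown geometrically until then, so $v\ge cV_0$ and at most $Cv$ collisions have occurred. Since $\mu$ is invariant, such initial conditions have measure at most $Cv$ times (\ref{bad}). Summing over dyadic intervals, the part of $\mathcal C\cap\{V_0\ge v\}$ that is ever lost has measure $O(e^{-c\ln^2v})$. In particular, the total loss is finite.

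For all other orbits of $\mathcal C$ the relative errors of successive periods decrease geometrically, and their sum is $O(V_0^{-c})$. Let $\Gamma(t)$ be the continuous function that equals $1$ on the first rest, is constant on every rest, keeps $\Gamma Q$ constant on the free legs and keeps $\Gamma P$ constant on the resonant legs. Here $Q$ is evaluated along the rectangle. Then $\Gamma(t+2\pi)=\lambda\Gamma(t)$ and
\begin{equation}\label{Vt}
V_n=V_0\,\Gamma(t_n)\,[1+O(V_0^{-c})],
\end{equation}
which is the exponential growth in time. To count collisions, let $\ell_*(t)$ be $P/q$ on the resonant legs and the value of $\ell$ along the rectangle at other times. On rests and free legs one collision advances $t-\delta\Phi$ by $\delta\ell+O(\delta^2)$. On resonant legs $q$ collisions take the time $\delta P[1+O(w^c)]$. Hence
\begin{equation}\label{count}
n=V_0\,[1+O(V_0^{-c})]\int_{t_0}^{t_n}\frac{\Gamma}{\ell_*}\,dt+O(1+t_n-t_0).
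\end{equation}
We define the positive periodic function
\begin{equation}\label{slope}
\Sigma(t)=\Gamma(t)\left[\int_{-\infty}^t\frac{\Gamma(\tau)}{\ell_*(\tau)}\,d\tau\right]^{-1}.
\end{equation}
Adding $n_\times=V_0/\Sigma(t_0)$ to eq. (\ref{count}) extends the integral to $-\infty$, and the last term is absorbed in the relative error. Division of eq. (\ref{Vt}) by the result gives eq. (\ref{law}) and ends the proof.

The law for the mean velocity follows. A collision changes $V$ by at most twice the largest speed of the wall, so every orbit obeys $V_n\le V_0+Cn$. If an ensemble gives probability $\Pi$ to the orbits that satisfy eq. (\ref{law}), then
\begin{equation}\label{mean}
c\,\Pi\,n\le\overline V_n\le\overline V_0+Cn\qquad\text{for all }n .
\end{equation}
For any ensemble with a positive density and a finite mean velocity, such as a Maxwellian one, $\Pi>0$ and the growth exponent is exactly $1$. The ensemble of Ref. \cite{HCCL} has a fixed $V_0$ and is uniform in $(\theta,\alpha,t)$. For $V_0>V_*$ it gives $\mathcal C$ a probability $\asymp V_0^{-\kappa}$. By our bound on the loss and Chebyshev's inequality, more than half of this is lost only for $V_0$ in a set of finite length. For every other $V_0>V_*$ we have $\Pi\ge cV_0^{-\kappa}$, where $\kappa$ may be chosen as small as desired. The additional average along the orbit used in Ref. \cite{HCCL} changes only the constants.

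Equation (\ref{law}) describes a plateau for $n\ll n_\times$ and linear growth for $n\gg n_\times$. The slope is periodically modulated, and for a small rectangle and ripple it is close to $\ell\ln\lambda/2\pi$. The gain $\lambda$ does not depend on the amplitude of the ripple, although the threshold $V_*$ does. The mechanism differs from the one proposed in Ref. \cite{HCCL}, which rests on a stationary angular distribution shaped by low period saddles. Here the angular distribution of the beam collapses onto a curve, and the particles stay in a thin band of rotation numbers that contains no low period orbit.

In summary, we have proved that an arbitrarily small, smooth and periodic deformation of a circle or an ellipse can produce super diffusion on a set of infinite measure, and we have obtained its slope and crossover from the geometry alone. The proof concerns the wall motions constructed above. It does not cover the harmonically driven oval of Ref. \cite{HCCL}, nor the stage of normal diffusion observed there at low velocities, and we have not estimated $V_*$.

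\end{document}
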